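\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Rigid Curves in Calabi-Yau Threefolds and the Real Limit of Complex Chern-Simons-Witten Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
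\maketitle

\begin{abstract}
We prove that the classical invariants of real Chern-Simons theory are limits of holomorphic ones. In any maximally degenerate family of Calabi-Yau threefolds, the Cheeger-Chern-Simons invariant of any flat $SL_n(\C)$-bundle on any closed oriented three-manifold is the limit of the normalized holomorphic Chern-Simons action of a family of algebraic vector bundles. The main step is a deformation theorem. Every algebraic one-cycle on a Calabi-Yau threefold deforms with the threefold up to algebraic equivalence, and over $\Qb$ every class in $K_0$ deforms exactly. To prove this we make a given curve infinitesimally rigid by gluing to it a von Staudt configuration of linear sections.
\end{abstract}
\tableofcontents

\section{Introduction}

Three dimensional Chern-Simons-Witten (CSW) theory has a complex counterpart, in which an oriented three-manifold becomes a Calabi-Yau (CY) threefold with a holomorphic volume form and a flat bundle becomes a holomorphic one. Its action is due to Witten \cite{W}. It led Donaldson and Thomas to the holomorphic Casson invariant \cite{DT}, \cite{T}. Its abelian case gives the holomorphic linking of curves, studied by Frenkel and Todorov \cite{FT} and by Khesin and Rosly \cite{KR}. In these works the real and the complex theory are related by analogy, and \cite{FT} points to the non-abelian case as the next problem.

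In this paper we show that for the classical non-abelian invariants the analogy is an actual passage to the limit. One degenerating family of CY threefolds, for example the mirror quintic, produces the Chern-Simons invariants of all flat bundles on all closed oriented three-manifolds. The reason is a property of algebraic cycles on CY threefolds which is of independent interest: they all deform.

Here is a more detailed description. A flat bundle $\rho:\pi_1(M)\to SL_n(\C)$ on a closed oriented three-manifold has an invariant $\CS(M,\rho)\in\C/\Z$. For a hyperbolic structure its imaginary part is $\pm\mathrm{Vol}(M)/4\pi^2$. Two holomorphic structures $E'$ and $E$ on one smooth bundle over a CY threefold $(X,\eta)$, with operators $\overline\partial$ and $\overline\partial+A$, have the invariant
\begin{equation}
\CS(E,E')=\pm\frac{1}{8\pi^2}\int_X \mathrm{Tr}\Big(A\wedge\overline\partial A+\frac23A\wedge A\wedge A\Big)\wedge\eta, \label{action}
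\end{equation}
defined modulo the periods of $\eta$. Let $X_t$ be any maximally degenerate family, with vanishing three-torus $T_t$. Theorem \ref{limit} provides, for every $(M,\rho)$, algebraic families of bundles such that
\[
\lim_{t\to0}\ \frac{\CS(E_t,E'_t)}{\int_{T_t}\eta_t}=\CS(M,\rho).
\]

Algebraic $K$-theory readily gives bundles with the required invariant on the singular fibre $X_0$. The difficulty is to move them off that fibre. Bundles and curves on a CY threefold are often obstructed: a general line on the Fermat quintic does not deform to nearby quintics \cite{AK}. We prove that these obstructions vanish in the Grothendieck group. \emph{If $X$ is a CY threefold over $\Qb$, possibly singular, without vector fields, then every class in $K_0(X)$ extends over an \'etale neighbourhood in every algebraic deformation of $X$} (Theorem \ref{extend}). A version over larger fields shows that \emph{every one-cycle on every smooth complex CY threefold deforms with it up to algebraic equivalence} (Theorem \ref{cycles}). Thus the specialization maps of Griffiths groups are surjective. This is special to the CY case. By a theorem of Green and Voisin \cite{Gr}, a cycle with non-torsion Abel-Jacobi invariant on a hypersurface of degree at least six in $\mathbb{P}^4$ never extends to the general such hypersurface.

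The proof takes place where the holomorphic linking has its pole. For two lines with directions $e_1,e_2$, separated by a vector $e_3$, the linking is proportional to $\det(e_1,e_2,e_3)^{-1}$ \cite{FT}. When two curves cross, the derivative of this determinant is a linear form on their deformations. Gluing the curves at the crossing removes one deformation and, by Serre duality, one obstruction. We show that enough linear sections of $X$ can be glued to a given curve to remove all of them (Theorem \ref{rigid}). Linear sections correspond to lines in a projective space, and their crossings encode the incidences of these lines. An infinitesimal form of the fundamental theorem of projective geometry then turns any remaining deformation into a derivation of $\cO_X$.

Both results have predecessors. Green, Griffiths and Kerr \cite{GGK} expressed limits of Abel-Jacobi invariants as regulators on the singular fibre; see also \cite{dA}. This constrains the possible limits, and our theorem is an existence statement in the opposite direction. Laporte and Walcher \cite{LW} found numerically a dilogarithmic limit for the van Geemen lines and suggested that it comes from Chern-Simons theory on a mirror Lagrangian. Such a Lagrangian was studied by Haney \cite{Ha}. In the abelian theory, Zhang \cite{Zh} recently obtained the real linking number of a hypersurface and a point as a limit of holomorphic ones in toric varieties. Clemens \cite{Cl} and Voisin \cite{V} constructed infinitely many independent cycles on general CY threefolds, and rigid curves on particular families were found in \cite{Kn} and \cite{Za}. These constructions do not start from a prescribed cycle. For a prescribed cycle there are Bloch's semiregularity criterion \cite{Bl} and the formal deformation theory of \cite{GG} and \cite{BEK}, which leaves algebraization open.

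The idea of attaching curves to remove obstructions comes from \cite{GHS} and, for K3 surfaces, from \cite{BHT} and \cite{LL}. Von Staudt configurations were used to control deformation spaces in \cite{P} and \cite{Va}. Generic forms of the fundamental theorem of projective geometry appear in \cite{KLOS}. The presence of higher $K$-groups of a field in $K_0$ of a union of hyperplanes goes back to \cite{DW}.

The sections are arranged in the following way.

In \textbf{Section 2} we define the real and the complex invariant by one universal class.

In \textbf{Section 3} we study the gluing of curves at crossings.

In \textbf{Section 4} we develop the infinitesimal projective geometry of linear sections.

In \textbf{Section 5} we construct the rigid curves.

In \textbf{Section 6} we deduce that vector bundles and cycles deform.

In \textbf{Section 7} we apply this to a maximal degeneration and prove the limit formula.

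Several questions remain. We do not control the rank or the stability of our bundles. Our results concern the classical action, and we make no claim about the higher terms of the path integral. It would be interesting to know whether the Reidemeister torsion of $(M,\rho)$ can be recovered in a similar limit.

\section{Chern-Simons Invariants and Their Complex Counterpart}

Let $G=GL_n(\C)$ and let $B_\bullet G$ be its simplicial classifying manifold. The manifolds $G^p$ are Stein, and averaging over $U(n)$ contracts the complex of holomorphic group cochains. Hence $H^q(B_\bullet G,\cO)=0$ for $q>0$, and
\[
H^3(B_\bullet G,\cO/\Z)\cong H^4(BG,\Z).
\]
Let $\cs$ be the class corresponding to $c_2$. A holomorphic bundle $E$ on a complex space $Y$ then has a natural class $\cs(E)\in H^3(Y,\cO/\Z)$ whose coboundary is $c_2(E)$. It is a truncation of the Chern class in Deligne cohomology \cite{EV}. The same isomorphism for $G\times G$ shows that $\cs$ is stable and obeys the Whitney formula. In particular it is additive on classes with $c_1=0$.

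\begin{definition}
For a closed oriented three-manifold $M$ and $\rho:\pi_1(M)\to SL_n(\C)$ we put
\[
\CS(M,\rho)=\langle\rho^*\cs,[M]\rangle\in\C/\Z,
\]
where $\cs$ is restricted to $G$ with the discrete topology.
\end{definition}

Up to a sign convention this is the Cheeger-Chern-Simons invariant \cite{ChS}. Indeed, the Chern-Weil cocycle $\omega$ of $c_2$ on $B_\bullet G$ consists of holomorphic forms of positive degree \cite{BSS}. So $\cs$ is represented by a cochain whose coboundary is the difference between $\omega$ and an integral cocycle, and the restriction of such a cochain to the discrete group defines the class of \cite{ChS}. We recall that $\CS(M,\rho)$ is constant on connected components of the representation variety \cite{ChS}. For a lift of the holonomy of a hyperbolic metric its imaginary part is $\pm\mathrm{Vol}(M)/4\pi^2$ \cite{Du}. For a subfield $k\subset\C$ the Hurewicz map also gives a homomorphism $\cs:K_3(k)\to\C/\Z$.

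\begin{definition}
Let $E,E'$ be holomorphic bundles with the same $c_2\in H^4(X,\Z)$ on a smooth CY threefold $(X,\eta)$. Lift $\cs(E)-\cs(E')$ to $u\in H^3(X,\cO)$. We put
\[
\CS(E,E')=\int_Xu\wedge\eta \quad\text{modulo the periods of }\eta .
\]
\end{definition}

For smoothly isomorphic bundles this is the action (\ref{action}). It also equals $\pm\int_\Gamma\eta$, where $\partial\Gamma$ is an algebraic cycle representing $c_2(E)-c_2(E')$. See \cite{T} and \cite{EV}.

\section{Crossing Curves in a Calabi-Yau Threefold}

In this section we reduce the construction of rigid curves to a problem of linear algebra. Until Section \ref{sdef} we work over an algebraically closed field $k$ of characteristic zero.

\subsection{Basic Definitions}

A \emph{CY threefold} will be a connected reduced projective Gorenstein scheme $X$ of pure dimension three with $\omega_X\cong\cO_X$ and $H^1(\cO_X)=H^2(\cO_X)=0$. It may be singular and reducible. We fix a generator $\eta$ of $\omega_X$.

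We say that $X$ \emph{has no derivations} if the sheaf of rings $\cO_X$ has no non-zero global derivation, $k$-linear or not. For $k=\Qb$ this means that $X$ has no vector fields. A smooth CY threefold has no vector fields, since $T_X\cong\Omega^2_X$ and $h^{2,0}=0$.

An \emph{immersed curve} is an unramified local complete intersection morphism $f:C\to X$, where $C$ is projective of pure dimension one. The curve may be disconnected, and different components may have the same image. The normal sheaf $N_f$ is locally free of rank two, and $\eta$ identifies $\det N_f$ with $\omega_C$. Serre duality gives
\begin{equation}
H^1(C,N_f)\cong H^0(C,N_f)^*. \label{serre}
\end{equation}
We call $f$ \emph{rigid} if $H^0(C,N_f)=0$.

\begin{definition}
A crossing is a pair of smooth points $a,a'\in C$ which map to the same smooth point $p\in X$ with different tangent lines. Its functional is
\[
e:H^0(N_f)\to T_pX/(T_aC+T_{a'}C)\cong k,\qquad e(v)=v(a)-v(a').
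\]
A framework is an immersed curve with a finite set of crossings, no point of $C$ being used twice. A motion of a framework is a section of $N_f$ killed by all their functionals.
\end{definition}

\subsection{The Gluing Criterion}

\begin{proposition}
\label{glue}Suppose that a framework has no non-zero motion. Then gluing its curve along some of the crossings gives a rigid immersed curve.
\end{proposition}

\textbf{Proof:} Choose crossings $(a_j,a'_j)$ whose functionals $e_j$ form a basis of $H^0(N_f)^*$, and glue each pair to a node. In suitable formal coordinates on $X$ the two branches are the $x$-axis and the $y$-axis, and the node has ideal $(xy,z)$. So the glued curve is immersed.

Let $s$ be a section of its normal bundle. At the $j$-th node write $s(xy)=u$, $s(z)=w$ and $\lambda_j=u(0)$. Then $s$ defines a meromorphic section $v$ of $N_f$, which on the two branches equals
\[
\frac ux\,\partial_y+w\,\partial_z\qquad\text{and}\qquad\frac uy\,\partial_x+w\,\partial_z .
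\]
Let $v'\in H^0(N_f)$ and write $\eta=h_j\,dx\wedge dy\wedge dz$. The meromorphic section $\eta(v,v',\cdot)$ of $\omega_C$ has residue $\lambda_jh_j(0)\,dz(v'(a_j))$ at $a_j$ and residue $-\lambda_jh_j(0)\,dz(v'(a_j'))$ at $a'_j$. It has no other poles. By the residue theorem
\[
\sum_j\lambda_jh_j(0)\,e_j(v')=0\quad\text{for all }v'.
\]
The $e_j$ are independent, so all $\lambda_j$ vanish and $v$ is regular. Since $w$ has the same value on both branches, $e_j(v)=0$ for all $j$. Hence $v=0$, and so $s=0$. Proposition \ref{glue} is proved. $\blacksquare$

\subsection{Linear Sections}

Fix a very ample line bundle $L$ such that $R=\bigoplus_mH^0(L^m)$ is generated by $V=H^0(L)$, $\dim V\geq6$, and $H^1(L^m)=H^2(L^m)=0$ for all $m\in\Z$. A high power of an ample bundle has these properties. The ring $R$ is Cohen-Macaulay.

Subspaces of $V$ of dimension $1,2,3$ will be called \emph{points}, \emph{pencils} and \emph{nets}. We write $X_W$ for the base scheme of $W\subset V$. A net is \emph{transversal} if $X_W$ is finite and reduced. Then a basis of $W$ gives local coordinates on $X$ at each point of $X_W$. A non-zero vector, a point or a pencil is \emph{good} if it lies in a transversal net. These conditions are open, and they are non-empty by Bertini's theorem. For the same reason a general pencil vanishing at a given smooth point of $X$ is good.

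A good point $H$ defines a reduced surface $X_H$, and a good pencil $\Lambda$ defines a reduced curve $X_\Lambda$. Since $R$ is Cohen-Macaulay,
\[
H^0(X_\Lambda,N)=\Hom(\Lambda,V/\Lambda),
\]
and a transversal net $W$ contains every section vanishing on $X_W$. We shall speak of a pencil and of its curve interchangeably, and write $v_\Lambda$ for the component of a motion.

Suppose that two pencils $\Lambda_1,\Lambda_2$ meet in a point $H=kh$ and span a transversal net $W$. Their curves cross at every $p\in X_W$, with functional $(v_{\Lambda_1}(h)-v_{\Lambda_2}(h))(p)$. To \emph{tie} $\Lambda_1$ to $\Lambda_2$ is to include all these crossings in the framework. A tie imposes the condition
\begin{equation}
v_{\Lambda_1}(h)\equiv v_{\Lambda_2}(h)\pmod{\Lambda_1+\Lambda_2}. \label{tie}
\end{equation}
We say that $v_\Lambda$ \emph{agrees} with $\delta\in\Hom(H,V/H)$ if $v_\Lambda(h)\equiv\delta(h)$ modulo $\Lambda$.

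\begin{lemma}
\label{joint}Let $v$ be a motion of a framework which contains pencils $\Lambda_1,\Lambda_2$ through $H$.

\textbf{i.} If they are tied, then $v_{\Lambda_1}$ and $v_{\Lambda_2}$ agree with a unique $\delta$.

\textbf{ii.} If $v_{\Lambda_1}$ and $v_{\Lambda_2}$ agree with $\delta$, and $\Lambda\supset H$ is tied to both pencils, then $v_\Lambda$ agrees with $\delta$.
\end{lemma}

\textbf{Proof:} The first claim restates (\ref{tie}). In the second, the nets $\Lambda+\Lambda_1$ and $\Lambda+\Lambda_2$ are different, because no point of $X_\Lambda$ is used twice. So $v_\Lambda(h)\equiv\delta(h)$ modulo their intersection, which is $\Lambda$. $\blacksquare$

\section{Infinitesimal Projective Geometry of Linear Sections}

We now study incidences of good points and pencils, ignoring for the moment the requirement that crossings be disjoint. The word ``general'' always refers to a non-empty Zariski open set. A subgroup of $V$ which spans $V$ is Zariski dense, so it contains general vectors.

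\subsection{Configurations and Their Displacements}

\begin{definition}
A configuration is a set of good points and good pencils in which each pencil contains at least two of the points. A displacement assigns $\delta_H\in\Hom(H,V/H)$ to each point and $v_\Lambda\in\Hom(\Lambda,V/\Lambda)$ to each pencil, so that $v_\Lambda$ agrees with $\delta_H$ whenever $H\subset\Lambda$. A configuration is determined by a set $S$ of its points if every displacement vanishing on $S$ is zero.
\end{definition}

For a finitely generated subgroup $\Gamma$ spanning $V$, let $\cK(\Gamma)$ be the configuration of all good points and pencils spanned by vectors of $\Gamma$.

\begin{lemma}
\label{seed}There is a finite set $S$ such that $\cK(\Gamma)$ is the directed union of its finite subconfigurations determined by $S$.
\end{lemma}

\textbf{Proof:} Identify $\Gamma$ with $\Z^r$ and use the Euclidean norm. The triples in $V^3$ which do not span a transversal net are the common zeros of polynomials of degree at most some $m$. Put $c=(m+1)\sqrt r$. Let $S$ consist of the good points spanned by vectors of norm at most $c^2$.

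Let $w\in\Gamma$ be good, with $|w|>c^2$. One of our polynomials, evaluated at $(w,a,a')$, is a non-zero polynomial in the $2r$ integer coordinates of $a,a'\in\Gamma$. It cannot vanish on a grid with $m+1$ values in each coordinate. So there are $a,a'$ for which $\langle w,a,a'\rangle$ is transversal and whose $j$-th coordinates lie in $\epsilon_j\{1,\dots,m+1\}$, where $\epsilon_j=\pm1$ and $\epsilon_jw_j\geq0$. Then $|a|\leq c$ and
\[
|w-a|^2\leq|w|^2-2|w|+c^2<|w|^2,
\]
and likewise for $a'$. The point $kw$ is the intersection of the good pencils $\langle a,w-a\rangle$ and $\langle a',w-a'\rangle$. A displacement vanishing at these four shorter vectors therefore vanishes at $kw$.

By induction on the norm, each point lies in a finite subconfiguration determined by $S$. Such subconfigurations are closed under finite unions and under adding a pencil through two of their points. Lemma \ref{seed} is proved. $\blacksquare$

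\subsection{The Fundamental Theorem}

A \emph{derivation of $V$} is an additive map $\nabla:V\to V$ satisfying $\nabla(\alpha w)=\alpha\nabla w+D(\alpha)w$ for some derivation $D$ of $k$. It induces a displacement of every configuration, by restriction to $H$ or $\Lambda$ followed by projection to $V/H$ or $V/\Lambda$. Fix a basis $x_0,\dots,x_N$ of $V$, and let $V_\Z$ be its integral span.

\begin{proposition}
\label{fund}Every finite set of good pencils lies in a finite configuration all of whose displacements are induced by derivations of $V$.
\end{proposition}

\textbf{Proof:} Let $\alpha_1,\dots,\alpha_n\in k$ be the coordinates of bases of the given pencils. Choose $m\geq1$ so that the ideal of relations among the $\alpha_j$ over $\Q$ is generated by integral polynomials of degree at most $m$. Let $\mathfrak a\subset k$ be the additive group generated by the monomials of degree at most $m$ in the $\alpha_j$, and put $\Gamma=\bigoplus_i\mathfrak a\,x_i$.

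The finite subconfigurations of Lemma \ref{seed} have finite dimensional spaces of displacements, and the restriction maps between these spaces are injective. Among the subconfigurations containing the given pencils take one whose space has minimal dimension. Each of its displacements extends uniquely to all larger ones, hence to $\cK(\Gamma)$. It is therefore enough to consider a displacement of $\cK(\Gamma)$. It gives $\delta(w)\in V/kw$ for good $w\in\Gamma$, and
\begin{equation}
\delta(w+w')\equiv\delta(w)+\delta(w')\pmod{\langle w,w'\rangle} \label{add}
\end{equation}
whenever $\langle w,w'\rangle$ is a good pencil.

\emph{An additive lift of $\delta$.} Fix a good $a\in\Gamma$ and a lift $a^*\in V$ of $\delta(a)$. Let $U$ be the set of $w\in\Gamma$ for which $\langle a,w\rangle$ is a good pencil. By (\ref{add}), for $w\in U$ there is a unique lift $A(w)$ of $\delta(w)$ such that $a^*+A(w)$ lifts $\delta(a+w)$.

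Suppose that $\langle a,w,w'\rangle$ is a transversal net. Then $a^*+A(w)+A(w')$ is congruent to $\delta(a+w+w')$ modulo both $\langle a+w,w'\rangle$ and $\langle a+w',w\rangle$, so it lifts $\delta(a+w+w')$. Consequently $A(w)+A(w')$ is congruent to $\delta(w+w')$ modulo $\langle a,w+w'\rangle$, as well as modulo $\langle w,w'\rangle$. So it lifts $\delta(w+w')$, and uniqueness gives
\begin{equation}
A(w+w')=A(w)+A(w'). \label{genadd}
\end{equation}

For $u\in\Gamma$ consider $A(u+w)-A(w)$, where $w$ and $u+w$ lie in $U$. By (\ref{genadd}) it does not change when $w$ is replaced by $w+y$ with $y$ general. Hence it is independent of $w$. It defines an additive map $\Gamma\to V$ extending $A$, which we still denote by $A$. If $u$ is good, then (\ref{add}) gives $A(u)\equiv\delta(u)$ modulo $\langle u,w\rangle$ for general $w$. Thus $A(u)$ lifts $\delta(u)$.

\emph{The Leibniz rule.} For $\alpha\in\mathfrak a$ the group $\Gamma_\alpha=\{w\in\Gamma:\alpha w\in\Gamma\}$ contains $V_\Z$. The map $w\mapsto A(\alpha w)-\alpha A(w)$ is additive on $\Gamma_\alpha$ and multiplies each good vector by a scalar. The scalars of two vectors spanning a good pencil are equal. Any two good vectors can be compared through a general third one, and every vector is a difference of good ones. So there is $D(\alpha)\in k$ with
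\[
A(\alpha w)=\alpha A(w)+D(\alpha)w\qquad(w\in\Gamma_\alpha).
\]
Taking $w=x_0$ shows that $D$ is additive. Taking $w=\beta x_0$ shows that $D(\alpha\beta)=\alpha D(\beta)+\beta D(\alpha)$ when $\alpha,\beta,\alpha\beta\in\mathfrak a$. By the choice of $m$, the values $D(\alpha_j)$ satisfy the linearizations of all relations among the $\alpha_j$. Hence $D$ extends to a derivation of $\Q[\alpha_1,\dots,\alpha_n]$, and then of $k$. The derivation of $V$ over $D$ with $\nabla x_i=A(x_i)$ equals $A$ on $\Gamma$. Proposition \ref{fund} is proved. $\blacksquare$

\subsection{Crossings Which Detect the Threefold}

\begin{proposition}
\label{test}Suppose that $X$ has no derivations. There are finitely many pairs of good pencils, each with one crossing, with the following property. If the normal fields induced by a derivation $\nabla$ of $V$ are killed by the functionals of these crossings, then $\nabla$ is a scalar.
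\end{proposition}

\textbf{Proof:} Let $p$ be a smooth point and let $s\in V$ vanish to second order at $p$. Take general $a,b,c\in V$ vanishing at $p$. The pencils $\langle c,a\rangle$ and $\langle c+s,b\rangle$ are good. Their curves cross at $p$ and span the tangent plane $dc=0$. The functional of this crossing takes the value $\pm(\nabla s)(p)$ on the fields induced by $\nabla$.

Extend $\nabla$ to $\mathrm{Sym}\,V$, and let $F$ be an element of degree $m$ in the ideal $I$ of $X$. Choose $y\in V$ with $y(p)\neq0$. Modulo the square of the homogeneous ideal of $p$ we have $F\equiv y^{m-1}s$, where $s\in V$ vanishes to second order at $p$ on $X$. Therefore
\[
(\nabla F)(p)=y(p)^{m-1}(\nabla s)(p),
\]
and one crossing forces $\nabla F$ to vanish at $p$.

Let $F$ run through a finite set of homogeneous generators of $I$. Since $X$ is reduced, there are finitely many smooth points such that a form of one of these degrees vanishing at all of them lies in $I$. The corresponding crossings force $\nabla I\subset I$. Then $\nabla$ induces a graded derivation of $R$, hence a derivation of $\cO_X$, which is zero. This means that $D=0$ and that the quotients $\nabla y/y$, $y\in V$, glue to a regular function on $X$. That function is constant. Proposition \ref{test} is proved. $\blacksquare$

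\section{The Existence Theorem for Rigid Curves}

It remains to realize a configuration by crossings at distinct points. This requires auxiliary curves, and these must be held fixed in their turn. We use eight copies of a rational configuration, placed in general position and tied to one another.

\subsection{General Position}

A subspace of $V$ is \emph{rational} if it is spanned by vectors of $V_\Z$.

\begin{lemma}
\label{generic}There are $g_i\in GL(V)$, $i\in\Z/8$, with the following properties.

\textbf{i.} Let $W_i$ be any rational subspaces. If $\sum\dim W_i=3$, then $\sum g_iW_i$ is a transversal net. If $\sum\dim W_i=4$, then $\sum g_iW_i$ has no base point on $X$.

\textbf{ii.} For each $p\in X$, any three of the eight linear forms $b\mapsto(g_ib)(p)$ are independent.
\end{lemma}

\textbf{Proof:} Put $G=GL(V)^8$. At a fixed $p$ the second condition fails in codimension $\dim V-2>3$. So it holds on a dense open subset of $G$.

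Fix the dimensions of the $W_i$. The tuples $(W_i)$ of arbitrary subspaces form a product of Grassmannians $O$, on which $G$ acts transitively. The tuples whose sum violates the required property form a proper closed subset $Z\subset O$. Take $r$ greater than the dimensions of the finitely many varieties $O$. By Kleiman's theorem \cite{Kl}, $r$ general translates of $Z$ have empty intersection.

Let $F_0\subset k$ be a finitely generated field over which $X\subset\mathbb{P}^N$ is defined in the basis $x_i$. Increasing $r$, choose an extension $F\subset k$ of degree $r$. The $r$ embeddings $\sigma:F\to k$ over $F_0$ map $G(F)$ onto a Zariski dense subset of $G^r$. Hence some $g\in G(F)$ satisfies the second condition and has $\bigcap_\sigma(g^\sigma)^{-1}Z=\emptyset$ for every $O$. If $o\in O$ were rational with $go\in Z$, then $g^\sigma o\in Z$ for all $\sigma$, which is impossible. Lemma \ref{generic} is proved. $\blacksquare$

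\subsection{Construction of the Framework}

\begin{theorem}
\label{rigid}Let $X$ be a CY threefold with no derivations. Let $\Sigma\subset X$ be a reduced curve which is locally defined by two equations. Then finitely many linear sections $X_\Lambda$ can be glued to $\Sigma$ and to one another, at nodes lying over smooth points of $X$, so that the resulting immersed curve is rigid.
\end{theorem}

\textbf{Proof:} By Proposition \ref{glue} we need a framework without motions, made of $\Sigma$ and good pencils.

\emph{Step 1. The eight copies.} For a rational point $Q$ and $i-j$ odd put $E_{ij}(Q)=E_{ji}(Q)=g_iQ+g_jQ$. We call this pencil an \emph{anchor} if $i-j=\pm1$ and a \emph{port} if $i-j=\pm3$. Two anchors and two ports pass through each $g_iQ$.

For a finite subconfiguration $\cK\subset\cK(V_\Z)$ we define a framework $\mathcal B(\cK)$. Its components are the anchors and ports of the points of $\cK$, and the pencils $g_i\Lambda$ for $\Lambda\in\cK$. At each $g_iQ$ we tie the two anchors to each other. We also tie each of them to the two ports and to every $g_i\Lambda$ with $Q\subset\Lambda$. The nets of the ties on a given component are obtained by adding to it the following subspaces:
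\[
\begin{array}{ll}
g_i\Lambda: & g_{i\pm1}Q\quad(Q\subset\Lambda);\\
E_{i,i+3}(Q): & g_{i+j}Q\quad(j=1,2,4,7);\\
E_{i,i+1}(Q): & g_{i+j}Q\quad(2\leq j\leq7),\qquad g_i\Lambda,\ g_{i+1}\Lambda\quad(\Lambda\supset Q).
\end{array}
\]
Each net has the form $\sum g_lW_l$ with rational $W_l$ of total dimension three. The sum of two nets on the same component has this form with total dimension four. By Lemma \ref{generic} the nets are transversal and no point is used twice. Note that the ties on a port do not depend on $\cK$.

\emph{Step 2. The main configuration.} Let $S$ be the set given by Lemma \ref{seed} for $\Gamma=V_\Z$. A non-zero normal field of $\Sigma$ is non-zero at infinitely many smooth points of $\Sigma$, and $X$ is smooth at these points. A general pencil through such a point gives a crossing whose functional does not kill this field. So we can choose finitely many good pencils crossing $\Sigma$ at distinct points, whose functionals have no common kernel in $H^0(\Sigma,N)$.

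Form a list consisting of these pencils, the pencils of Proposition \ref{test}, and the ports of the points of $S$. Let $\cJ$ be a configuration given for them by Proposition \ref{fund}. Append all pencils of $\cJ$ to the list, and call the result $\cL$. Each entry of $\cL$ will be a separate component, even if a pencil is repeated. We include the crossings with $\Sigma$ and those of Proposition \ref{test}.

\emph{Step 3. The spokes.} For every entry $\Lambda$ of $\cL$ and every point $H\subset\Lambda$ of $\cJ$, introduce two indices $r$, and put $\Lambda_r=\Lambda$ and $H_r=H$. Choose a general tuple of vectors $b_r\in V_\Z$. In particular the points $kb_r$ are good, distinct and outside $S$. The \emph{spoke} with index $r$ is
\[
P_r=H_r+k\,g_0b_r .
\]
Tie $P_r$ to $\Lambda_r$, to every other spoke $P_{r'}$ with $H_{r'}=H_r$, and to the ports $E_{03}(kb_r)$ and $E_{05}(kb_r)$.

Finally, choose a finite $\cK\subset\cK(V_\Z)$ which is determined by $S$ and contains all $kb_r$. Our framework consists of $\Sigma$, the entries of $\cL$, the spokes and $\mathcal B(\cK)$. The ports of $S$ in the original list are identified with the corresponding components of $\mathcal B(\cK)$.

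\emph{Step 4. The new ties are admissible.} By the second part of Lemma \ref{generic}, the values at any point of $X$ of any $j\leq3$ of the sections $g_ib_r$ are independent linear functions of the tuple $(b_r)$. By Bertini's theorem, for a general tuple these $j$ sections have no common zero on a prescribed closed set of dimension less than $j$. They also cut a prescribed reduced subscheme of dimension $j$ in a finite reduced scheme.

The new nets are $\Lambda_r+k\,g_0b_r$ and
\[
H_r+\langle g_0b_r,g_0b_{r'}\rangle,\qquad H_r+\langle g_0b_r,g_jb_r\rangle\quad(j=3,5).
\]
They are therefore transversal. There are three kinds of components on which a point might be used twice.

On an entry $\Lambda$ of $\cL$, the points used in Steps 1 and 2 form a finite set fixed before the choice of the $b_r$. The sections $g_0b_r$ do not vanish there, and no two of them have a common zero on $X_\Lambda$.

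On a spoke $P_r$, a point shared by the tie with $\Lambda_r$ and another tie would be a common zero of two of our sections on the curve $X_{\Lambda_r}$. A point shared by any other two ties would be a common zero of three of them on the surface $X_{H_r}$.

On a port $E_{0j}(kb_r)$, a point shared by the tie with $P_r$ and a tie with an anchor would be a common zero on $X_{H_r}$ of $g_0b_r$, $g_jb_r$ and a third section $g_lb_r$.

None of these occurs, so we have a framework.

\emph{Step 5. There are no motions.} Let $v$ be a motion. For a point $H$ of $\cJ$, Lemma \ref{joint} shows that the spokes through $H$ agree with one $\delta_H$, and then that all entries of $\cL$ through $H$ agree with it. If no entry contains $H$, put $\delta_H=0$. Repeated entries have the same $v_\Lambda$, since they contain two points of $\cJ$. We obtain a displacement of $\cJ$. By Proposition \ref{fund} it is induced by a derivation of $V$, and by Proposition \ref{test} that derivation is a scalar. Hence all $\delta_H$ vanish, and $v=0$ on all entries of $\cL$. By the choice made in Step 2, $v=0$ on $\Sigma$.

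The two anchors through $g_iQ$ define a displacement $\delta_{i,Q}$ of that point. The ports and the pencils $g_i\Lambda$ through it agree with $\delta_{i,Q}$. So for each $i$ we get a displacement of $g_i\cK$. For $Q\in S$ the two ports through $g_iQ$ belong to $\cL$, and therefore $\delta_{i,Q}=0$. Since $\cK$ is determined by $S$, all $\delta_{i,Q}$ vanish. Every component of $\mathcal B(\cK)$ contains two of these points, so $v=0$ on $\mathcal B(\cK)$.

A spoke $P_r$ agrees with zero at $H_r$. By Lemma \ref{joint}, applied to its two ports, it also agrees with zero at $k\,g_0b_r$. So $v=0$ on the spokes. Theorem \ref{rigid} is proved. $\blacksquare$

\section{\label{sdef}Deformation of Vector Bundles and Algebraic Cycles}

Rigid curves and linear sections both deform with the threefold. By Theorem \ref{rigid} they account for the whole Grothendieck group $K_0$ of vector bundles. From now on $k$ is an algebraically closed subfield of $\C$.

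\subsection{The Extension Theorem}

\begin{theorem}
\label{extend}Let $Y$ be a CY threefold over $k$ with no derivations. Let $\cX\to B$ be a flat projective morphism of quasi-projective complex schemes whose fibre over $b$ is $X=Y_\C$. Then for every $\xi\in K_0(Y)$ there are an \'etale neighbourhood $B'$ of $b$ and a class in $K_0(\cX\times_BB')$ which restricts to $\xi_\C$ on $X$.
\end{theorem}

\textbf{Proof:} The classes which extend in this way form a subring $K\subset K_0(Y)$. We use two standard facts. First, the relative Hilbert scheme of a flat projective family is smooth over the base at a regularly embedded subscheme with $H^1(N)=0$ \cite[I.2]{Ko}. Such a subscheme thus extends to a flat family over an \'etale neighbourhood. Second, a coherent sheaf which is flat over the base and perfect on one fibre is perfect near that fibre. So, after shrinking the base, it has a class in $K_0$.

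It follows that $K$ contains the classes of smooth points. A sufficiently ample Cartier divisor $Z$ has $H^1(\cO_Z(Z))=0$, because $H^2(\cO_X)=0$. So all line bundles extend to line bundles. By the Koszul resolution $K$ also contains the classes of the linear sections.

Let $f:C\to Y$ be rigid. Embed $C$ in $Y\times\mathbb{P}^n$ by means of a very ample bundle with $H^1(\cO_C(1))=0$. The embedding is regular, and its normal bundle $N'$ fits into an exact sequence
\[
0\to T_{\mathbb{P}^n}|_C\to N'\to N_f\to0 .
\]
The Euler sequence and (\ref{serre}) give $H^1(N')=0$. So $C$ extends to a flat family of curves, which is finite over $\cX\times_BB'$ after shrinking $B'$. The direct image of its structure sheaf shows that $[f_*\cO_C]\in K$.

For the rigid curve of Theorem \ref{rigid} we have
\[
[f_*\cO_C]=[\cO_\Sigma]+\sum_\Lambda[\cO_{Y_\Lambda}]-\sum_p[\cO_p],
\]
where $p$ runs through the images of the new nodes. Hence $[\cO_\Sigma]\in K$ for every $\Sigma$ as in that theorem.

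Now let $E$ be a bundle of rank $r\geq2$. After twisting we may assume that it is globally generated. Take $r-1$ general sections. By \cite{Kl} their rank never drops by two. The scheme $\Sigma$ where it drops by one is empty or a curve, is smooth over the smooth locus of $Y$, and meets the singular locus in a finite set. It is locally defined by two equations, so it is Cohen-Macaulay and therefore reduced. The exact sequence
\[
0\to\cO_Y^{\,r-1}\to E\to I_\Sigma\otimes\det E\to0
\]
shows that $[E]\in K$. Theorem \ref{extend} is proved. $\blacksquare$

\subsection{Cycles on Complex Threefolds}

\begin{lemma}
\label{descent}A complex CY threefold $X$ without vector fields has the form $Y_\C$, where $Y$ is a CY threefold with no derivations over an algebraically closed subfield $k\subset\C$.
\end{lemma}

\textbf{Proof:} Embed $X$ by a complete very ample linear system, and let $O$ be its $PGL$-orbit in the Hilbert scheme. Choose $y\in O$ whose field of definition has minimal transcendence degree over $\Qb$. Let $k$ be the algebraic closure of that field, $Y$ the corresponding $k$-scheme, and $Z$ the closure of $y$ over $\Qb$.

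A derivation $\theta$ of $\cO_Y$ restricts to a derivation $D$ of $k$. Suppose that $D\neq0$. Then $D$ defines a non-zero tangent vector to $Z$ at $y$. The automorphism $1+\epsilon\theta$ shows that the associated first order deformation of $Y$ is abstractly trivial. Since $H^1(\cO_Y)=0$, the vector is tangent to $O$.

Thus the differential of the action map $PGL\times Z\to\mathrm{Hilb}$ is not injective at $(1,y)$. As $y$ is generic in $Z$, the fibres of this map have positive dimension. The stabilizer of $y$ is finite, so $Z_\C\cap O$ contains a curve. Some rational function on $Z$, defined over $\Qb$, is non-constant on this curve and takes a rational value at one of its points. That point of $O$ has smaller transcendence degree than $y$, a contradiction. Hence $D=0$, and $\theta$ is a vector field, so $\theta=0$. Lemma \ref{descent} is proved. $\blacksquare$

\begin{theorem}
\label{cycles}Let $\cX\to B$ be a smooth projective family of complex CY threefolds over a smooth variety, and let $Z$ be a one-cycle on a fibre $X_b$. There are an \'etale neighbourhood $B'$ of $b$ and a cycle of codimension two on $\cX\times_BB'$ whose restriction to $X_b$ is algebraically equivalent to $Z$. If $X_b$ and $Z$ are defined over $\Qb$, it can be taken rationally equivalent to $Z$.
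\end{theorem}

\textbf{Proof:} Write $X_b=Y_\C$ as in Lemma \ref{descent}; in the second case take the given model over $k=\Qb$. Spread $Z$ out over a smooth $k$-variety and specialize to a $k$-point. This replaces $Z$ by an algebraically equivalent cycle $\sum n_iZ_i$ defined over $k$. The class $\xi=\sum n_i[\cO_{Z_i}]$ satisfies $c_2(\xi)=-\sum n_iZ_i$ in the Chow group \cite[15.3]{Fu}. Extend $\xi$ by Theorem \ref{extend} and take minus the second Chern class. Theorem \ref{cycles} is proved. $\blacksquare$

If $Z$ is homologous to zero, so is its extension on the nearby fibres. We obtain the following consequence.

\begin{corollary}
In a smooth projective family of CY threefolds over a smooth complex curve, the specialization map from the Griffiths group of the geometric generic fibre to that of any closed fibre is surjective.
\end{corollary}

\section{The Real Limit of the Complex Theory}

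We now apply Theorem \ref{extend} to the singular fibre of a maximal degeneration. We first check that this fibre has no vector fields. Then we place the real invariants on it.

\subsection{Minimal Models of Maximal Degenerations}

A smooth projective family of CY threefolds over a punctured algebraic curve $B-\{0\}$ is \emph{maximally degenerate} if its monodromy on $H^3$ around $0$ has a Jordan block of size four. After a finite base change and shrinking $B$, it has a \emph{minimal model} $\pi:\cX\to B$. This is a projective $\Q$-factorial model with $K_\cX\sim0$, with reduced fibre $X_0$, and with $(\cX,X_0)$ divisorially log terminal \cite{Fj}, \cite{NXY}. The \emph{strata} of $X_0$ are the connected components of the intersections of its irreducible components. We shall use three known facts.

\textbf{a.} The variety $\cX$ is Gorenstein, and the sheaves $R^i\pi_*\cO$ are locally free and commute with base change, because $X_0$ is Du Bois \cite{KK}. Thus $X_0$ is a CY threefold in our sense.

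\textbf{b.} The dual complex of $X_0$ is a closed pseudomanifold of dimension three \cite[4.2.4]{NX}. That is, every component contains a $0$-stratum, every $1$-stratum contains exactly two $0$-strata, and any two $0$-strata are joined by a chain of $1$-strata.

\textbf{c.} Along the $1$-strata, $\cX$ is smooth and $X_0$ has strict normal crossings \cite[Section 4]{NXY}. By adjunction the $1$-strata are rational curves.

Let $\eta$ generate $\omega_{\cX/B}$, and fix a $0$-stratum $p$. Near $p$ a local parameter on $B$ has the form $t=z_0z_1z_2z_3$. The \emph{vanishing torus} is
\[
T_t=\{|z_0|=|z_1|=|z_2|=|z_3|\}\subset X_t .
\]
Near $p$ the form $\eta$ is a unit times $d\log z_1\wedge d\log z_2\wedge d\log z_3$. So $\int_{T_t}\eta_t$ has a non-zero limit as $t\to0$.

\begin{proposition}
\label{fields}The fibre $X_0$ has no vector fields.
\end{proposition}

\textbf{Proof:} Since $H^1(\cO_{X_0})=0$, the group $\mathrm{Aut}^0(X_0)$ preserves an ample bundle $L$, and so it is linear. If it is non-trivial, it contains $\mathbb{G}_a$ or $\mathbb{G}_m$. It preserves every stratum.

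Suppose that $\mathbb{G}_a$ acts non-trivially on a component. That component is equivariantly birational to $\mathbb{A}^1\times Z$. The form $\eta_0$ is invariant, since $\mathbb{G}_a$ has no characters. So on this component it equals $ds\wedge\beta$, with $\beta$ a rational form on $Z$. It has a double pole along $s=\infty$. This is impossible, since the component together with the polar divisor of $\eta_0$ is log canonical.

Suppose that $\mathbb{G}_m$ acts, and linearize $L$. At a $0$-stratum $q$ let $\mu(q)$ be the weight of $L$. Let $w(q)$ be the sum of the weights on the tangent lines of the four $1$-strata through $q$. Let a $1$-stratum $C$ join $q$ to $q'$, with tangent weight $u$ at $q$. For any equivariant line bundle $N$ on $C$, the weight at $q$ minus the weight at $q'$ is $u\deg N$. Apply this to $L$. Apply it also to $T_C$ and to the normal bundles of $C$ in the three $2$-strata containing it. The degrees of these four bundles add up to $-K_\cX\cdot C=0$. We get
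\[
\mu(q)-\mu(q')=u\deg_CL,\qquad w(q)=w(q').
\]
So $w$ is constant. Where $\mu$ is maximal the four weights are non-negative, and where it is minimal they are non-positive. Hence $w=0$, and at a maximum of $\mu$ all four weights vanish. The adjacent $0$-strata are then maxima too. By connectedness, $\mathbb{G}_m$ acts trivially on the tangent space at every $0$-stratum, and therefore on every component. Proposition \ref{fields} is proved. $\blacksquare$

\subsection{Classes Supported at a Point}

By Lemma \ref{descent} we can write $X_0=Y_\C$, where $Y$ has no derivations over some $k\supset\Qb$. Let $U$ be a small affine neighbourhood of $p$ in $Y$, with components $U_0,\dots,U_3$. Put
\[
Z_d=(U_0\cup\dots\cup U_d)\cap U_{d+1}\cap\dots\cap U_3 .
\]
Then $\dim Z_d=d$, $Z_0=p$ and $Z_3=U$. For $d\geq1$, $Z_d$ is the union of
\[
Z'_d=(U_0\cup\dots\cup U_{d-1})\cap U_{d+1}\cap\dots\cap U_3\quad\text{and}\quad Z''_d=U_d\cap\dots\cap U_3,
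\]
whose scheme-theoretic intersection is $Z_{d-1}$. On the complex spaces, the Mayer-Vietoris sequences of these closed covers are exact for the sheaves $\Z$ and $\cO$, hence for $\cO/\Z$. Three coboundary maps in cohomology with support at $p$ carry $1\in H^0(p,\Z)$ to a class
\[
\tau\in H^3_p(X_0,\Z).
\]
We use the same letter for its image in $H^3(X_0,\Z)$.

\begin{proposition}
\label{kthree}For every $\alpha\in K_3(k)$ there is $\xi\in K_0(Y)$ which vanishes in the topological $K$-theory of $X_0$ and satisfies $\cs(\xi)=\pm\cs(\alpha)\,\tau$ in $H^3(X_0,\cO/\Z)$.
\end{proposition}

\textbf{Proof:} Let $K^p(Z)$ be the non-connective $K$-theory spectrum of $Z$ with support at $p$ \cite{TT}. Let $P_d$ be the homotopy fibre product of $K^p(Z'_d)$ and $K^p(Z''_d)$ over $K^p(Z_{d-1})$. We claim that the map
\begin{equation}
\pi_{3-d}K^p(Z_d)\to\pi_{3-d}P_d \label{onto}
\end{equation}
is surjective.

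The fibre of $K^p(Z_d)\to P_d$ is the spectrum of sections with support at $p$ of a Zariski sheaf of spectra $\Phi$. The stalks of its homotopy sheaves are birelative groups $K_q(A;I,J)$ with $I\cap J=0$. These vanish for $q\leq1$ \cite{GL}, \cite{Ke}. Moreover $\Phi$ is supported on $Z_{d-1}$. So in the descent spectral sequence \cite[10.3]{TT} the term $H^s_p(\pi_q\Phi)$ vanishes unless $q\geq2$ and $s\leq d-1$. The fibre has no homotopy in degree $2-d$, which proves the claim.

Put $\alpha_0=\alpha\in\pi_3K^p(Z_0)$. Using (\ref{onto}), choose successively $\alpha_d\in\pi_{3-d}K^p(Z_d)$ lifting the boundary $\partial\alpha_{d-1}\in\pi_{3-d}P_d$. By excision $\alpha_3\in\pi_0K^p(Y)$. Let $\xi$ be its image in $K_0(Y)$.

By Gillet's construction \cite{Gi}, the universal class $\cs$ gives a natural map of pointed spaces from the $K$-theory space of $Z$ to a space with homotopy groups $\pi_q=H^{3-q}(Z_\C,\cO/\Z)$. Being natural, it passes to supports and commutes with the boundary maps of homotopy fibre products. For the target our closed covers give homotopy cartesian squares, by the Mayer-Vietoris sequences above. Hence $\cs(\alpha_d)=\pm\partial\,\cs(\alpha_{d-1})$, which yields the formula. The same argument applies to the natural map to topological $K$-theory. There $\alpha$ goes to zero, since $\pi_3(BU)=0$. Proposition \ref{kthree} is proved. $\blacksquare$

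\subsection{The Limit Formula}

\begin{theorem}
\label{limit}Let $\cX\to B$ be a minimal model of a maximally degenerate family of CY threefolds. Let $M$ be a closed oriented three-manifold and $\rho:\pi_1(M)\to SL_n(\C)$ a representation. There are an \'etale neighbourhood $B'$ of $0$ and algebraic vector bundles $\cE,\cE'$ on $\cX\times_BB'$ with the following properties. For small $t$ the bundles $\cE_t$ and $\cE'_t$ are topologically isomorphic and have trivial determinant, and a single valued holomorphic branch of their invariant satisfies
\begin{equation}
\lim_{t\to0}\ \frac{\CS(\cE_t,\cE'_t)}{\int_{T_t}\eta_t}=\CS(M,\rho)\quad\text{in }\C/\Z. \label{main}
\end{equation}
The same holds with $\cs(\alpha)$ on the right, for any $\alpha\in K_3(\Qb)$.
\end{theorem}

\textbf{Proof:} Every component of the representation variety has a point over $\Qb$. So we may assume that $\rho$ takes values in $SL_n(\Qb)$. The space $BSL(\Qb)^+$ is simply connected, hence the Hurewicz map $K_3(\Qb)\to H_3(SL(\Qb),\Z)$ is onto. A preimage $\alpha$ of $\rho_*[M]$ has $\cs(\alpha)=\CS(M,\rho)$. It is therefore enough to prove the last statement.

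Let $\lambda\in\C$ represent $\cs(\alpha)$, and let $\xi$ be given by Proposition \ref{kthree}. By Theorem \ref{extend} it extends to a class $[\cE]-[\cE']$ over some $B'$. Choose a disc $\Delta$ around $0$ so small that the inclusion of $X_0$ in $\cX_\Delta=\pi^{-1}(\Delta)$ is a homotopy equivalence. Add $(\det\cE)^{-1}$ and a large trivial bundle to both bundles. Then they are topologically isomorphic on $\cX_\Delta$. Their determinants are trivial on each fibre, since $H^1(\cO_{X_t})=0$.

The difference $\cs(\cE)-\cs(\cE')$ lifts to a class $u\in H^3(\cX_\Delta,\cO)$. By Proposition \ref{kthree}, $u|_{X_0}=\pm\lambda\tau$ modulo $H^3(X_0,\Z)=H^3(\cX_\Delta,\Z)$. Changing the lift, we may assume that
\begin{equation}
u|_{X_0}=\pm\lambda\tau\quad\text{in }H^3(X_0,\cO). \label{central}
\end{equation}

Next we identify $\tau$ on the nearby fibres. Near $p$ consider the map
\[
\varphi=(|z_0|,|z_1|,|z_2|,|z_3|)\in\mathbb{R}^4/\mathbb{R}(1,1,1,1)\cong\mathbb{R}^3 .
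\]
On $X_0$, the component $z_i=0$ is the preimage of the cone where the $i$-th coordinate is smallest. These four cones cover $\mathbb{R}^3$. For this cover the analogue of $Z_d=Z'_d\cup Z_d''$ is homeomorphic to $\mathbb{R}^d$ divided into two half-spaces. Therefore $\tau$ is the pullback of a generator of $H^3_{\{0\}}(\mathbb{R}^3,\Z)$. For small $\Delta$ the set $\varphi^{-1}(0)$ is closed in $\cX_\Delta$, and the same pullback extends $\tau$ to $\tilde\tau\in H^3(\cX_\Delta,\Z)$. For $t\neq0$ the map $\varphi|_{X_t}$ is a submersion along its zero set $T_t$. So $\tilde\tau|_{X_t}$ is Poincar\'e dual to $\pm T_t$.

By (\ref{central}) and base change, $u\mp\lambda\tilde\tau$ gives a section of $R^3\pi_*\cO$ which vanishes at $t=0$. By relative duality, integration against $\eta$ extends to a homomorphism $R^3\pi_*\cO\to\cO_\Delta$. Hence
\[
\int_{X_t}u\wedge\eta_t=\pm\lambda\int_{T_t}\eta_t+O(t).
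\]
The left side is a holomorphic branch of $\CS(\cE_t,\cE'_t)$, and the period on the right has a non-zero limit. Exchanging $\cE$ and $\cE'$ if necessary, we obtain (\ref{main}). Theorem \ref{limit} is proved. $\blacksquare$

Passing to second Chern classes gives a statement about curves.

\begin{corollary}
Let $M$ be a closed oriented hyperbolic three-manifold. After a finite base change, every maximally degenerate family of CY threefolds carries an algebraic family of one-cycles $Z_t=\partial\Gamma_t$ such that
\[
\lim_{t\to0}\ \mathrm{Im}\,\frac{\int_{\Gamma_t}\eta_t}{\int_{T_t}\eta_t}=\frac{\mathrm{Vol}(M)}{4\pi^2}.
\]
\end{corollary}

\begin{remark}
Two branches of $\CS(\cE_t,\cE'_t)$ differ by a period. So another branch with a finite limit changes the left side of (\ref{main}) by an element of a finitely generated group which depends only on the family. For the mirror quintic this group lies in $\Q$, because every period which is not a rational multiple of $\int_{T_t}\eta_t$ involves $\log t$; see \cite{LW}. In that family the volume is thus determined by the cycles $Z_t$ alone.
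\end{remark}

\end{document}
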